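# Physical measures for dominated splittings: hyperbolicity on average is enough

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a $C^{1+\alpha}$ diffeomorphism with a dominated splitting, we give necessary and sufficient conditions for finitely many hyperbolic SRB measures, with indices compatible with the splitting, to describe almost every orbit. No subbundle is assumed to be uniformly hyperbolic, and it suffices that each subbundle have a definite sign *on average*. This extends theorems of Mi–Cao, Burguet and Cao–Mi. The main step shows that almost every point which is non-uniformly expanded along one bundle of a dominated splitting, and non-uniformly contracted along the other, lies in the basin of a hyperbolic SRB measure. This removes the hypothesis of simultaneous hyperbolic times from a theorem of Alves, Bonatti and Viana.

## 1. Introduction

### 1.1. Setting

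Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a closed Riemannian manifold $M$. Let $\Lambda$ be a compact invariant set, not necessarily attracting, and put $W(\Lambda)=\{x:\omega(x)\subset\Lambda\}$. When no measure is named, "almost every" refers to volume.

Write $\mathcal M(x)$ for the compact connected set of limit points of $\frac1n\sum_{j<n}\delta_{f^jx}$. The basin of $\nu$ is $B(\nu)=\{x:\mathcal M(x)=\{\nu\}\}$, and $\nu$ is *physical* if $B(\nu)$ has positive volume.

Following [CE], let $\mathcal O(\Lambda)$ be the set of *pseudo-physical* measures: those $\mu$ such that $\{x\in W(\Lambda):\mathcal M(x)\cap\mathcal N\ne\emptyset\}$ has positive volume for every neighbourhood $\mathcal N$ of $\mu$. This is a compact set of invariant measures on $\Lambda$. It contains $\mathcal M(x)$ for almost every $x\in W(\Lambda)$.

In a dominated splitting we list the strongest bundle first. For an invariant bundle $E$, let $\lambda_E^-(y)$ and $\lambda_E^+(y)$ be its smallest and largest Lyapunov exponents, and put $\lambda_E^\pm(\mu)=\int\lambda^\pm_E\,d\mu$. We call $E$ *definite* at $y$ if its exponents at $y$ are all positive or all negative.

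If $E\oplus F$ is dominated, a *Gibbs $E$-state* is an invariant probability with $\lambda_E^->0$ almost everywhere and with absolutely continuous conditional measures on the Pesin manifolds tangent to $E$. For uniformly expanded $E$ these are the Gibbs $u$-states. For $E=0$ every invariant probability counts as a Gibbs $E$-state.

A *hyperbolic SRB measure* is an **ergodic** measure with no zero exponent and with absolutely continuous conditional measures on unstable manifolds. Its *index* is the number of positive exponents. Periodic sinks are included, with index $0$. All these measures are physical.

### 1.2. Previous results

Mi and Cao [MC] considered $C^2$ diffeomorphisms with a partially hyperbolic splitting $E^u\oplus E^c\oplus E^s$, where $E^c$ is definite for every ergodic Gibbs $u$-state. They proved that there are finitely many physical measures and that their basins cover almost all of $M$. Burguet [Bu] obtained this conclusion for attractors with several one-dimensional center bundles, when every ergodic SRB measure is hyperbolic.

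The strongest extension of [MC] known to us is due to Cao and Mi [CM]. It treats $C^{1+\alpha}$ attracting sets with a splitting $E^u\oplus C_1\oplus\dots\oplus C_k\oplus E^s$, where every $C_i$ is definite for every ergodic Gibbs $u$-state. Their main tool concerns attracting sets with a dominated splitting $E\oplus F$. It states that almost every $x$ having some $\mu\in\mathcal M(x)$ with
$$\lambda_E^->0\quad\mu\text{-a.e.},\qquad \mu\{\lambda_F^+<0\}>0 \tag{1.1}$$
lies in the basin of a hyperbolic SRB measure.

A second line of work starts with Alves, Bonatti and Viana [ABV]. Let $\phi,\psi$ be continuous extensions to $M$ of $-\log\|(Df|E)^{-1}\|$ and $\log\|Df|F\|$, and let $S_n$ denote Birkhoff sums. Consider the condition
$$\liminf_n \tfrac1nS_n\phi(x)>0>\limsup_n\tfrac1nS_n\psi(x).\tag{1.2}$$
To our knowledge, physical measures have been obtained from (1.2) only under further hypotheses:

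- $F$ is uniformly contracted [ABV, ADLP, BY] or one-dimensional [BY] (see also [AP]);
- $F$ is mostly contracting on all center-unstable disks [Va];
- expansion and contraction occur at the same times. This is expressed by a positive density of simultaneous hyperbolic times [ABV, §6], by effective hyperbolicity [CDP], or by a positive average of the *minimum* of the two rates [BLT]. The last two works do not require domination.

### 1.3. New results

**Theorem A.** *Let $T_\Lambda M=E_1\oplus\dots\oplus E_k$ be a dominated splitting, and put $G_j=E_1\oplus\dots\oplus E_j$, $G_0=0$. The following are equivalent.*

*(i) $\Lambda$ supports only finitely many hyperbolic SRB measures, each has index $\dim G_j$ for some $j$, and their basins cover almost all of $W(\Lambda)$.*

*(ii) For $0\le j<k$, if $\mu\in\mathcal O(\Lambda)$ is a Gibbs $G_j$-state, then $E_{j+1}$ is definite $\mu$-almost everywhere.*

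*(iii) For every $\mu\in\mathcal O(\Lambda)$ and every $i$, either $\lambda^-_{E_i}(\mu)>0$ or $\lambda^+_{E_i}(\mu)<0$.*

*In particular, (i) holds if, for each $j<k$, the bundle $E_{j+1}$ is definite for every ergodic Gibbs $G_j$-state.*

When $E_1=E^u$, pseudo-physical measures are Gibbs $u$-states, so the hypotheses of [MC] and [CM] imply (ii). With one-dimensional centers, an ergodic Gibbs $G_j$-state for which $E_{j+1}$ is not definite is a non-hyperbolic SRB measure. So the finiteness theorem of [Bu] also follows.

Theorem A needs no uniformly expanded bundle, no uniformly contracted bundle and no trapping region. Condition (iii) involves only integrated exponents, and assumes nothing about individual ergodic components.

The theorem rests on a statement about individual orbits.

**Theorem B.** *Let $T_\Lambda M=E\oplus F$ be dominated, with $E,F\neq0$. For almost every $x\in W(\Lambda)$ the following are equivalent.*

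*(a) $x$ lies in the basin of a hyperbolic SRB measure of index $\dim E$.*

*(b) Some $\mu\in\mathcal M(x)$ satisfies $\int_{\{\lambda_F^+<0\}}\lambda_E^-\,d\mu>0$.*

*(c) Every $\mu\in\mathcal M(x)$ satisfies $\lambda_E^-(\mu)>0>\lambda_F^+(\mu)$.*

The inequality in (b) is weaker than (1.1), since it allows zero and negative exponents along $E$. The principal novelty is (c)$\Rightarrow$(a). The difficulty is that the two inequalities in (c) could come from different ergodic components. For instance, consider the average of two measures with $(\lambda_E^-,\lambda_F^+)=(2,1)$ and $(-1,-2)$. It satisfies both inequalities but has no hyperbolic component of index $\dim E$.

**Corollary C.** *In the setting of Theorem B, almost every $x\in W(\Lambda)$ satisfying (1.2) lies in the basin of a hyperbolic SRB measure. For each $\chi>0$, finitely many such basins cover almost all the points for which both limits in (1.2) have modulus at least $\chi$.*

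Viana [Vi] conjectured that nonzero exponents at almost every point imply the existence of a physical measure. The next corollary proves this when the center splits into lines. Its hypothesis concerns only the orbit of $x$.

**Corollary D.** *Let $TM=E^u\oplus E^c_1\oplus\dots\oplus E^c_k\oplus E^s$ be partially hyperbolic, with $E^u,E^s\ne0$ and $\dim E_i^c=1$. Almost every $x$ such that*
$$\liminf_n\left|\tfrac1n\log\|Df^n|E^c_i(x)\|\right|>0\qquad(1\le i\le k)$$
*lies in the basin of a hyperbolic SRB measure.*

### 1.4. Method

Section 3 shows that measures seen at hyperbolic times are absolutely continuous along $E$. It uses the hyperbolic times of [ABV], a density argument as in [MC], and a decomposition into expanding and neutral parts in the spirit of [BCS, BY].

Section 4 contains the main new argument. An observation going back to Liao [L] gives infinitely many simultaneous hyperbolic times, and (c) bounds the ratio of consecutive ones. For a renewal process with independent, identically distributed gaps, such a bound forces the mean gap to be finite, by work of Kesten and Erickson [K, Er]. We prove a dynamical version of this fact. Independence is replaced by shadowing, which lets us insert a long gap of one orbit into any other.

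## 2. Preliminaries

In Sections 2–4, $T_\Lambda M=E\oplus F$ is dominated and $E,F\ne0$.

### 2.1. Facts from Pesin theory

We use the following standard facts [R, BP, LY]. See [Br] for the results of [LY] in class $C^{1+\alpha}$.

**(P1)** There is an invariant Borel set $\mathcal R\subset\{\lambda_E^->0\}$, of full measure in that set for every invariant measure on $\Lambda$, with the following properties. At each $y\in\mathcal R$, forward and backward Birkhoff averages of continuous functions exist and agree. Moreover,
$$W^E(y)=\Big\{y':\limsup_n\tfrac1n\log d(f^{-n}y,f^{-n}y')<-\max(0,\lambda_F^+(y))\Big\}$$
is an immersed manifold tangent to $E_y$.

Call a Borel subset of $\mathcal R$ *thin* if it has zero volume in every $W^E(y)$. By the Lebesgue decomposition of conditional measures, an invariant probability on $\mathcal R$ is a Gibbs $E$-state exactly when it vanishes on thin sets. Almost all ergodic components of a Gibbs $E$-state are Gibbs $E$-states (see [Va], [CM, §2]).

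**(P2)** The local stable manifolds through a Pesin block form an absolutely continuous lamination. The Jacobians of its holonomies between uniformly transverse $C^1$ disks are bounded away from $0$ and $\infty$.

Let $\nu$ be a hyperbolic SRB measure. For $\nu$-a.e. $z$, almost every point of the unstable manifold $W^u(z)$ lies in $B(\nu)$. Also, given a set $\Gamma$ with $\nu(\Gamma)>0$, for $\nu$-a.e. $z\in\Gamma$ there is a Pesin block $\Gamma'$ such that $\Gamma\cap\Gamma'\cap B(\nu)$ has positive leaf volume in every neighbourhood of $z$ in $W^u(z)$.

In particular $B(\nu)\cap W(\operatorname{supp}\nu)$ has positive volume. Hence there are at most countably many hyperbolic SRB measures.

**(P3)** For any invariant measure, the set where all exponents are negative is, modulo zero, a countable union of periodic sinks. The same holds for positive exponents and periodic sources.

### 2.2. Adapted pairs

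A pair $(u,v)$ of smooth functions on $M$ is *adapted* if, for some Riemannian metric,
$$\log\|Df|F\|<v<u<-\log\|(Df|E)^{-1}\|\quad\text{on }\Lambda.$$
The Birkhoff average $\bar u$ then satisfies $\lambda_F^+\le\bar u\le\lambda_E^-$.

**Lemma 2.1.** *There is a countable family of adapted pairs with the following properties.*

1. *For each invariant $\mu$ on $\Lambda$, the integral $\int u\,d\mu$ can be made arbitrarily close to $\lambda_E^-(\mu)$.*
2. *If $\lambda_E^-(\mu)>0>\lambda_F^+(\mu)$ on a compact set $\mathcal K$ of invariant measures on $\Lambda$, then some pair satisfies $\int u\,d\mu>0>\int v\,d\mu$ for all $\mu\in\mathcal K$.*

*Proof.* Put $\phi_p=-\frac1p\log\|(Df^p|E)^{-1}\|$ and $\psi_p=\frac1p\log\|Df^p|F\|$. For large $p$ we have $\psi_p<\phi_p$. Submultiplicativity, averaged over the residues modulo $p$, gives
$$\|Df^n|F_y\|\le C_pe^{S_n\psi_p(y)},\qquad \|Df^{-n}|E_y\|\le C_pe^{-S_n\phi_p(f^{-n}y)}.$$
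So, for $\delta>0$, the series
$$\sum_{n\ge0}e^{-2S_n(\psi_p+\delta)(y)}|Df^n\xi|^2\quad(\xi\in F_y),\qquad \sum_{n\ge0}e^{2S_n(\phi_p-\delta)(f^{-n}y)}|Df^{-n}\xi|^2\quad(\xi\in E_y)$$
define continuous squared norms. In these norms, $\log\|Df|F\|\le\psi_p+\delta$ and $-\log\|(Df|E)^{-1}\|\ge\phi_p-\delta$.

Declare $E\perp F$, extend the metric to $M$, and approximate it by a smooth one. For small rational $\delta$, smooth approximations of $\phi_p-2\delta$ and $\psi_p+2\delta$ form an adapted pair.

Along $p=2^i$, the integrals $\int\phi_p\,d\mu$ increase to $\lambda_E^-(\mu)$, and $\int\psi_p\,d\mu$ decrease to $\lambda_F^+(\mu)$. This gives (1), and (2) follows by compactness. ∎

### 2.3. Local geometry

Fix an adapted pair and use its metric. Choose $c>0$ such that the two outer inequalities in the definition hold with margin $3c$. Extend $E$ and $F$ continuously to a compact neighbourhood $U$ of $\Lambda$ on which $v<u$.

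An *$E$-graph at $x$* is the graph in $T_xM$ of a $C^1$ map $E_x\to F_x$ which vanishes at $0$ and has derivative of norm at most $\beta$. We define $F$-graphs symmetrically. A *disk of radius $s$ at $x$* is a set $\exp_x(\gamma\cap\{|\xi|<s\})$, where $\gamma$ is an $E$-graph.

Using a cut-off, extend $\exp_{fx}^{-1}\circ f\circ\exp_x$ from a small ball of uniform radius to a diffeomorphism $f_x:T_xM\to T_{fx}M$ whose derivative is everywhere close to $D_xf$. Choose $\beta$ small, and then choose $U$ and the cut-off radius small. The usual graph transform [HPS] gives the following, for orbits in $U$.

**(G1)** The map $f_x$ sends $E$-graphs onto $E$-graphs, and expands distances on them by at least $e^{u(x)+2c}$. The map $f_x^{-1}$ sends $F$-graphs onto $F$-graphs, and expands distances on them by at least $e^{-v(x)+2c}$.

**(G2)** Suppose that the orbits of $x$ and $y$ stay close up to time $n$. Let $L_x,L_y$ be the tangent planes at $0$ to $E$-graphs at $x$ and $y$. Then
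$$\Big|\log\frac{|\det Df^n|L_x|}{|\det Df^n|L_y|}\Big|\le C\Big(1+\sum_{j<n}d(f^jx,f^jy)^\alpha\Big).$$

Indeed, in the charts along the orbit of $x$, the distance $\vartheta_j$ between the $j$-th images of the planes satisfies $\vartheta_{j+1}\le\tau\vartheta_j+Cd(f^jx,f^jy)^\alpha$, with $\tau<1$ by domination. Summing gives (G2).

**Lemma 2.2.** *There is $C_1\ge1$ such that the following holds for all small $r_0$. Suppose that the forward orbit of $y$ stays in $U$ and $S_nv(y)\le2$ for all $n$. Let $\Delta$ be a disk of radius $r_0$ at $x$, with $d(x,y)<\delta\le r_0/C_1$. Then some $z\in\Delta$ satisfies $d(z,x)<C_1\delta$ and $d(f^nz,f^ny)\le C_1\delta e^{-cn}$ for all $n\ge0$.*

*Proof.* Pull back $F_{f^ny}$ by the maps $f_{f^jy}$ and take a limit. This gives a $\beta$-Lipschitz graph over $F_y$. By (G1), the $n$-fold composition multiplies norms on it by at most $e^{2-cn}$. Near $0$ it is therefore a stable manifold of $y$, of uniform size. It is uniformly transverse to $\Delta$, so the two meet within $O(\delta)$ of $x$ and $y$. ∎

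Take a compact neighbourhood $U'\subset\operatorname{int}U$ of $\Lambda$. Let $X$ be the set of points of $W(\Lambda)$ whose forward orbit stays in $U'$. Every point of $W(\Lambda)$ has an iterate in $X$.

Cover $U'$ by the inner halves of finitely many small boxes, each foliated by parallel plaques $D$ almost tangent to $E$. Let $X_D$ be the part of $X\cap D$ in the inner half of the box, and let $m$ be the volume on $D$. By Fubini's theorem, a Borel subset of $X$ is null if it meets every $X_D$ in an $m$-null set.

Call $x\in D$ *admissible* if it lies within $r_0$ of $X_D$ and its forward orbit stays within $r_0$ of $U'$. Fix $r_0$ so small that the preceding estimates apply, that $D\cap B(x,r_0)$ is a disk of radius $r_0$ at every admissible $x$, and that
$$(\operatorname{Lip}u+\operatorname{Lip}v)\,\frac{r_0}{1-e^{-c}}\le\min(1,c).\tag{2.1}$$
Put $r=r_0/(20C_1)$. The symbol $\asymp$ denotes comparison up to constants independent of the points and times involved.

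### 2.4. Hyperbolic times

Write $\Phi_x(n)=S_nu(x)$ and $\Psi_x(n)=S_nv(x)$. Define
$$H(x)=\{n\ge0:\Phi_x(n)\ge\Phi_x(j)\text{ for }0\le j\le n\},$$
$$P(x)=\{n\ge0:\Psi_x(n)\ge\Psi_x(j)\text{ for }j\ge n\}.$$
The elements of $H(x)$ are the *hyperbolic times*. Those of $T(x)=H(x)\cap P(x)$ are the *simultaneous times*. A *weak hyperbolic time* is a hyperbolic time for $u+c$ in place of $u$. All intervals of times are intervals of integers.

**Lemma 2.3.** *If $x\in X$, $i\in H(x)$, $j\in P(x)$ and $i\le j$, then $[i,j]$ meets $T(x)$.*

*Proof.* Let $t$ be the first element of $P(x)$ in $[i,j]$. Any maximum point of $\Psi_x$ on $[i,t]$ lies in $P(x)$, so it equals $t$. Hence, for $i\le s\le t$,
$$\Phi_x(t)-\Phi_x(s)\ge\Psi_x(t)-\Psi_x(s)\ge0.$$
Since $i\in H(x)$, it follows that $t\in H(x)$. ∎

For $x\in D$ put
$$d_n(x,y)=\max_{0\le j\le n}d(f^jx,f^jy),\qquad V_n(x,s)=\{y\in D:d_n(x,y)<s\},$$
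and $J_n(x)=|\det Df^n|T_xD|$.

**Lemma 2.4.** *Let $n$ be a weak hyperbolic time of an admissible point $x$, and let $s\le r_0$. Then $\Delta_n(x,s):=f^nV_n(x,s)$ is a disk of radius $s$ at $f^nx$. For $y\in V_n(x,s)$ and $j\le n$,*
$$d(f^jx,f^jy)\le e^{-c(n-j)}d(f^nx,f^ny),\qquad J_n(y)\asymp J_n(x).$$
*In particular, $m(V_n(x,s))\asymp s^{\dim E}/J_n(x)$.*

*Proof.* Iterate by the maps $f_{f^jx}$ an $E$-graph representing $D$ at $x$. By (G1), the iterates $\xi_j$ of any of its points satisfy $|\xi_j|\le e^{-c(n-j)}|\xi_n|$. If $|\xi_n|<s$, they all lie in the region where the lifts represent $f$. This gives the disk and the contraction. The distortion bound follows from (G2). ∎

We also use a **covering principle**. Any family of such sets $V_n(x,s)$, with $s$ fixed, has a disjoint subfamily $V_{n_i}(x_i,s)$ such that the sets $V_{n_i}(x_i,2s)$ contain all the original centers. To see this, select disjoint sets greedily in order of increasing $n$.

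## 3. Measures seen at hyperbolic times

Let $K^\rho$ denote the open $\rho$-neighbourhood of $K$.

**Lemma 3.1.** *Let $K$ be compact and thin, and let $\theta>0$. There is $\rho>0$ such that, for almost every $x\in X$, the set $\{n\in H(x):f^nx\in K^\rho\}$ has upper density at most $\theta$.*

*Proof.* We first claim that for each $\varepsilon>0$ there are $\rho$ and $L$ such that
$$\operatorname{vol}\big(\Delta_n(x,3r)\cap K^{2\rho}\big)\le\varepsilon\tag{3.1}$$
whenever $x\in X_D$, $n\in H(x)$, $n\ge L$ and $f^nx\in K^\rho$.

Otherwise, take counterexamples with $n\to\infty$ and $\rho\to0$. By the Arzelà–Ascoli theorem, a subsequence of the closed disks converges to a Lipschitz graph $\Delta$ centered at some $z\in K$. The reverse Fatou lemma, applied in the domains of the graphs, gives $\operatorname{vol}(\Delta\cap K)>0$.

Passing to the limit in the definition of $H$ and in (G1), we obtain, for $y\in\Delta$ and $j\ge0$,
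$$S_ju(f^{-j}z)\ge0,\qquad d(f^{-j}y,f^{-j}z)\le3r\,e^{-S_ju(f^{-j}z)-2cj}.$$
Thus $\bar u(z)\ge\max(0,\lambda_F^+(z))$, and $\Delta\subset W^E(z)$. This contradicts thinness and proves the claim.

Increase $L$ so that $re^{-cL}\le\rho$. Fix times $L\le n_1<\dots<n_s$ with gaps at least $L$. Let $Y$ be the set of $x\in X_D$ such that $n_i\in H(x)$ and $f^{n_i}x\in K^\rho$ for all $i$. Put $N_i=\bigcup_{x\in Y}V_{n_i}(x,r)$. Lemma 2.4 gives
$$N_{i+1}\subset N_i\cap f^{-n_i}K^{2\rho}.$$

Choose a maximal $2r$-separated subset of $(Y,d_{n_i})$. The sets $V_{n_i}(\cdot,r)$ around its points are disjoint and lie in $N_i$, while the sets $V_{n_i}(\cdot,3r)$ cover $N_i$. By (3.1) and Lemma 2.4, $m(N_{i+1})\le C\varepsilon\,m(N_i)$, with $C$ independent of $\varepsilon$ and $L$. Hence $m(Y)\le(C\varepsilon)^{s-1}m(D)$.

Suppose that more than $\theta NL$ of the times in the statement lie in $[L,L+NL)$. Then more than $\theta N$ of them lie in one residue class modulo $L$. The set of $x\in X_D$ for which this happens has measure at most
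$$L\,2^N(C\varepsilon)^{\theta N-1}m(D).$$
Choose $\varepsilon$ with $(C\varepsilon)^\theta<1/2$ and apply the Borel–Cantelli lemma. ∎

Let $\nu$ be a hyperbolic SRB measure on $\Lambda$ of index $\dim E$. An open set $O$ is a *trap for $\nu$* if $\operatorname{vol}(\Delta\cap B(\nu))$ is bounded away from zero over all disks $\Delta$ of radius $r$ centered in $O$.

By (P2), $\nu$-a.e. point $z$ lies in a trap. Indeed, take the points of $\Gamma'\cap B(\nu)$ in a small neighbourhood of $z$ in $W^u(z)$. Their local stable manifolds cross, uniformly transversally, every disk centered close enough to $z$.

**Lemma 3.2.** *Let $O$ be a trap for $\nu$. Almost every $x\in X$ such that $f^nx\in O$ for infinitely many $n\in H(x)$ lies in $B(\nu)$.*

*Proof.* Otherwise there is a compact set $Y\subset X_D\setminus B(\nu)$ of such points with $m(Y)>0$. Let $O'\supset Y$ be open in $D$. Every $x\in Y$ has a time $n\in H(x)$ with $f^nx\in O$ and $V_n(x,r)\subset O'$.

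By Lemma 2.4, $B(\nu)$ fills a fixed proportion of each of these sets. The covering principle then gives $m(O'\setminus Y)\ge\kappa\,m(Y)$, with $\kappa>0$ independent of $O'$. This contradicts outer regularity. ∎

Fix a countable base $\mathcal B$ of open sets, closed under finite unions. For $O\in\mathcal B$, let $\theta(O)$ be the essential supremum over $x\in X$ of the upper density of $\{n\in H(x):f^nx\in O\}$. Let $X^*\subset X$ be the full-volume subset on which all these densities are at most $\theta(O)$, and on which Lemma 3.2 holds for all traps in $\mathcal B$ and all $\nu$.

Let $\hat f=f\times\text{shift}$ act on $M\times\{0,1\}^{\mathbb N}$. Take points $x_i\in X^*$, with repetitions allowed, and empirical limits $\hat\mu_i$ of $(x_i,\mathbf 1_{H(x_i)})$ under $\hat f$. If $\hat\mu_i\to\hat\mu$, we call $\hat\mu$ a *marked limit*. We associate with it three measures on $M$:

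- $\mu$ is the projection of $\hat\mu$;
- $\eta$ is the projection of $\hat\mu$ restricted to $\{\omega_0=1\}$;
- $\mu_0$ is the projection of $\hat\mu$ restricted to $\{\omega_j=0\text{ for all }j\ge1\}$.

Note that $\eta\le\mu$ and $\mu_0\le\mu$.

**Proposition 3.3.** *Every marked limit has the following properties.*

1. *$\eta$ vanishes on thin sets.*
2. *$\mu_0$ is invariant and $\int u\,d\mu_0\le0$. Moreover, $\mu_0|_S=\mu|_S$ for every invariant Borel set $S$ with $\eta(S)=0$.*
3. *If $\eta\{\lambda_F^+<0\}>0$, then $\mu$ is a hyperbolic SRB measure of index $\dim E$, and $x_i\in B(\mu)$ for all large $i$.*

*Proof.* (1) For $O\in\mathcal B$ we have $\eta(O)\le\theta(O)$, because $O$ is open. Lemma 3.1 therefore gives $\eta(K)=0$ for every compact thin set $K$. Inner regularity gives (1).

(2) The set defining $\mu_0$ is forward invariant, hence invariant modulo $\hat\mu$. So $\mu_0$ is invariant.

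Let $t<t'\le\infty$ be consecutive hyperbolic times of a point $x$, and recall that $0\in H(x)$. We have $\Phi_x(s)\le\Phi_x(t)$ for $t\le s<t'$. Put $Z_L=\{\omega_1=\dots=\omega_L=0\}$, where $L\ge1$. The times in $[t,t')$ at which the marked orbit lies in $Z_L$ form the interval $[t,t'-L)$. Hence all Birkhoff sums of the continuous function $u\mathbf 1_{Z_L}$ along the marked orbit are nonpositive. It follows that $\int_{Z_L}u\,d\hat\mu\le0$. Letting $L\to\infty$ gives $\int u\,d\mu_0\le0$.

If $S$ is invariant and $\eta(S)=0$, then $\hat\mu(S\times\{\omega_j=1\})=0$ for every $j$. This gives the last assertion.

(3) The measure $\eta$ is carried by the points $z$ with $S_ju(f^{-j}z)\ge0$ for all $j$. So $\lambda_E^-\ge3c$ holds $\eta$-almost everywhere, and $S=\mathcal R\cap\{\lambda_F^+<0\}$ has $\eta(S)>0$.

Countable unions and iterates of thin sets are thin. We may therefore choose an invariant thin set $N\subset S$ of maximal $\mu$-measure. By (1), $\eta(S\setminus N)>0$. By (P1), the normalized restriction of $\mu$ to $S\setminus N$ is a Gibbs $E$-state. Its ergodic components are hyperbolic SRB measures of index $\dim E$.

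Consequently $\mu$-a.e. point of $S\setminus N$ lies in a trap belonging to $\mathcal B$. One such trap $O$, for some $\nu$, has $\eta(O)>0$. Then $\hat\mu_i(O\times\{\omega_0=1\})>0$ for large $i$, so $x_i\in B(\nu)$ by the definition of $X^*$. Hence $\mu=\nu$. ∎

**Proposition 3.4.** *Let $\mu\in\mathcal O(\Lambda)$.*

1. *If $\lambda_E^->0$ $\mu$-almost everywhere, then $\mu$ is a Gibbs $E$-state.*
2. *If $\int_{\{\lambda_F^+<0\}}\lambda_E^-\,d\mu>0$, then $\mu$ is a hyperbolic SRB measure of index $\dim E$. Moreover, almost every $x\in W(\Lambda)$ with $\mu\in\mathcal M(x)$ lies in $B(\mu)$.*

*Proof.* For any adapted pair, almost every point of $W(\Lambda)$ has an iterate in $X^*$. So $\mu$ is the projection of a marked limit.

In case (1), suppose that $\mu$ is not a Gibbs $E$-state, and let $S$ be an invariant thin set with $\mu(S)>0$. In case (2), let $S=\{\lambda_F^+<0\}$. In both cases $I:=\int_S\lambda_E^-\,d\mu$ is positive, and $\lambda_E^->0$ holds $\mu$-almost everywhere outside $S$. In case (2) the latter follows from domination.

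By Lemma 2.1, choose the adapted pair so that $\int(\lambda_E^--\bar u)\,d\mu<I$. The integrand is nonnegative. So, by Proposition 3.3(2), every marked limit projecting to $\mu$ satisfies
$$\int\lambda_E^-\,d\mu_0\le\int u\,d\mu_0+\int(\lambda_E^--\bar u)\,d\mu<I.$$
If $\eta(S)=0$, then $\mu_0|_S=\mu|_S$, and the left side is at least $I$. Therefore $\eta(S)>0$.

In case (1) this contradicts Proposition 3.3(1). In case (2), Proposition 3.3(3) gives the first assertion. Applied to constant sequences $x_i=x\in X^*$, it also gives the second. ∎

## 4. Simultaneous times have positive density

Fix an adapted pair.

**Proposition 4.1.** *For almost every $x\in X$ satisfying*
$$\liminf_n\Phi_x(n)/n>0>\limsup_n\Psi_x(n)/n,\tag{4.1}$$
*the set $T(x)$ has positive upper density.*

The proof occupies this section. Suppose that the proposition fails.

### Step 1. A uniform set of counterexamples

Under (4.1), both $H(x)$ and $P(x)$ are infinite. By Lemma 2.3, so is $T(x)$.

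Partition $M$ into finitely many Borel *cells* of diameter less than $\rho:=r/(4C_1)$. By Fubini's and Egorov's theorems, there are a plaque $D$ and a compact set $A\subset X_D$ with $m(A)>0$ satisfying the following.

- **(A1)** There are $\sigma,K_0>0$ such that $\Phi_x(n)\ge\sigma n-K_0$ and $\Psi_x(n)\le-\sigma n+K_0$ for all $x\in A$ and $n\ge0$.
- **(A2)** $\sup_{x\in A}\#(T(x)\cap[0,N])=o(N)$.
- **(A3)** There are $k_0\ge1$ and a set $\mathcal S$ of cells with this property: for every $x\in A$, the points $f^kx$ with $k\in T(x)$ and $k\ge k_0$ lie in cells of $\mathcal S$, and they visit each cell of $\mathcal S$ infinitely often.

Put $\mathcal P=\{(x,k):x\in A,\ k\in T(x),\ k\ge k_0\}$.

### Step 2. Flat intervals

Shadowing perturbs Birkhoff sums, so it does not preserve $T(x)$. We therefore describe gaps in a way that is stable under bounded errors.

For any $x$ with $\sup\Psi_x<\infty$, put
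$$a_x(n)=\max_{j\le n}\Phi_x(j),\qquad b_x(n)=-\sup_{j\ge n}\Psi_x(j),\qquad e_x(n)=\sup_{j\ge n}\Psi_x(j)-\Psi_x(n).$$
The functions $a_x$ and $b_x$ are nondecreasing. For $i\le j$, define the *progress*
$$\pi_x(i,j)=\min\{a_x(j)-a_x(i),\ b_x(j)-b_x(i)\}.$$
It is superadditive: $\pi_x(i,l)\ge\pi_x(i,j)+\pi_x(j,l)$.

Call $[i,j]$ *$L$-flat for $x$* if $\pi_x(i,j)\le L$. Empty intervals count as flat. Subintervals of $L$-flat intervals are $L$-flat. We need three facts.

**(F1)** *For $x\in A$, an interval disjoint from $T(x)$ is a union of two $0$-flat intervals.*

Split the interval at its first hyperbolic time, if there is one. Before that time $a_x$ is constant. From that time on, the interval contains no element of $P(x)$, by Lemma 2.3. So $b_x$ is constant there.

**(F2)** *There is an integer $Q_0$ such that, for $x\in A$ and $i\ge1$, the interval $[i,Q_0i]$ is not a union of three $27$-flat intervals. Moreover, $\pi_x(i,j)\to\infty$ as $j\to\infty$.*

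Let $K_1=\max(\|u\|_\infty,\|v\|_\infty)$. By (A1), $\pi_x(i,j)\ge\sigma j-K_0-K_1i$. Hence there is an integer $Q_1$ such that every $27$-flat interval $[i,j]$ with $i\ge1$ has $j+1\le Q_1i$. Take $Q_0=Q_1^3$.

**(F3)** *Let $(x,k)\in\mathcal P$, $z\in V_k(x,r)$ and $e_z(k)\le1$. Then $|\pi_z-\pi_x|\le4$ on subintervals of $[0,k]$, and $e_x(i)\le e_z(i)+1$ for $i\le k$.*

By Lemma 2.4 and (2.1), sums of $u$ or $v$ over any subinterval of $[0,k)$ differ by at most $1$ between the two orbits. For $i\le k$, restricting the supremum over $j\ge i$ to $j\in[i,k]$ changes nothing for $x$, and changes it by at most $1$ for $z$. Thus $|a_z-a_x|\le1$ and $|b_z-b_x|\le2$ on $[0,k]$. The bound on $e_x$ follows in the same way.

### Step 3. Transplanting gaps

For $(x,k)\in\mathcal P$ and $n\ge0$, let $Y(x,k,n)$ be the set of $y\in A\cap V_k(x,r)$ such that

- $e_y(k)\le2$, and
- $[k,k+n]$ is a union of three $20$-flat intervals for $y$.

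Put
$$g(n)=\sup_{(x,k)\in\mathcal P}J_k(x)\,m(Y(x,k,n)).$$
This function is nonincreasing, and it is bounded by Lemma 2.4. It plays the role of the tail of the gap distribution.

For each ordered pair of cells in $\mathcal S$, use (A3) to fix a *connecting segment* $w,fw,\dots,f^\ell w$ from the first cell to the second. We take it to be the piece of the orbit of a point of $A$ between two of its simultaneous times. By (A1), we can take it so long that
$$r_0e^{-c\ell}<r/4,\qquad S_\ell v(w)\le-2.\tag{4.2}$$
Let $\ell_*$ be the largest of these finitely many lengths.

Let $Z(x,k,n)$ be the Borel set of $z\in V_k(x,r/2)$ such that

- $e_z(k)\le1$, and
- $[k+\ell_*,k+n]$ is a union of three $23$-flat intervals for $z$.

The points of $Z(x,k,n)$ need not belong to $A$.

**Lemma 4.2.** *There is $\kappa>0$ such that $m(Z(x,k,n))\ge\kappa\,g(n)/J_k(x)$ for all $(x,k)\in\mathcal P$ and $n\ge0$.*

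*Proof.* Fix $(x',k')\in\mathcal P$ and put $Y=Y(x',k',n)$. Take the connecting segment $w,\dots,f^\ell w$ from the cell of $f^kx$ to the cell of $f^{k'}x'$. Put $q=k+\ell$ and $r_1=2C_1r=r_0/10$.

*Construction of a map $h:Y\to D$.* Apply Lemma 2.2 to the disk $\Delta_k(x,r_0)$ and the point $w$. This gives $z_0\in V_k(x,r/4)$ with
$$d(f^{k+j}z_0,f^jw)\le\tfrac r4e^{-cj}\qquad(j\ge0).$$
The point $z_0$ is admissible. Since $k\in H(x)$ and $\ell\in H(w)$, inequality (2.1) shows that $q$ is a weak hyperbolic time of $z_0$.

For $y\in Y$ we have $d(f^qz_0,f^{k'}y)<r/4+\rho+r<2r$ and $e_y(k')\le2$. A second application of Lemma 2.2 gives $h(y)\in V_q(z_0,r_1)$ with
$$d(f^{q+j}h(y),f^{k'+j}y)\le r_1e^{-cj}\qquad(j\ge0).\tag{4.3}$$
By (4.2) and Lemma 2.4, $h(y)\in V_k(x,r/2)$. The point $h(y)$ is also admissible.

*The image lies in $Z(x,k,n)$.* Consider the sequence
$$\mathbf x=(x,\dots,f^{k-1}x,\ w,\dots,f^{\ell-1}w,\ f^{k'}y,f^{k'+1}y,\dots).$$
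Define $a_{\mathbf x},b_{\mathbf x},e_{\mathbf x},\pi_{\mathbf x}$ by summing $u$ and $v$ along it. The distances between $\mathbf x$ and the orbit of $h(y)$ have sum at most $r_0/(1-e^{-c})$. By (2.1), corresponding sums of $u$ or $v$ differ by at most $1$.

We have $e_w(0)=0$, $S_\ell v(w)\le-2$ and $e_y(k')\le2$. Hence $e_{\mathbf x}(k)=0$, and so $e_{h(y)}(k)\le1$.

The time $q$ is hyperbolic for $\mathbf x$. Also $a_y(k')-\Phi_y(k')\le1$, because $y\in V_{k'}(x',r)$ and $k'\in H(x')$. So the increments of $a_{\mathbf x}$ after $q$ differ by at most $1$ from those of $a_y$ after $k'$. The corresponding increments of $b_{\mathbf x}$ and $b_y$ are equal. Therefore
$$\pi_{h(y)}(q+i,q+j)\le\pi_{\mathbf x}(q+i,q+j)+2\le\pi_y(k'+i,k'+j)+3.$$
Since $[k+\ell_*,k+n]\subset[q,q+n]$, we conclude that $h(y)\in Z(x,k,n)$.

*The measure estimate.* Let $O\supset Z(x,k,n)$ be open in $D$. If $t\ge0$ and $k'+t\in H(y)$, then $q+t$ is hyperbolic for $\mathbf x$, hence weakly hyperbolic for $h(y)$. For each $y\in Y$, choose such a $t$ so large that $V_{q+t}(h(y),r_1)\subset O$.

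By the covering principle, there are disjoint sets $V_{q+t_i}(h(y_i),r_1)\subset O$ such that the sets $V_{q+t_i}(h(y_i),2r_1)$ cover $h(Y)$. By (4.3) and the inclusion $Y\subset V_{k'}(x',r)$, the sets $V_{k'+t_i}(y_i,4r_1)$ cover $Y$.

By (G2), (4.3), Lemma 2.4 and the bound $\ell\le\ell_*$,
$$\frac{J_{k'+t_i}(y_i)}{J_{k'}(x')}\asymp\frac{J_{k'+t_i}(y_i)}{J_{k'}(y_i)}\asymp\frac{J_{q+t_i}(h(y_i))}{J_q(h(y_i))}\asymp\frac{J_{q+t_i}(h(y_i))}{J_k(x)}.$$
Consequently,
$$J_{k'}(x')\,m(Y)\le C\sum_i\frac{J_{k'}(x')}{J_{k'+t_i}(y_i)}\le C'\sum_i\frac{J_k(x)}{J_{q+t_i}(h(y_i))}\le C''J_k(x)\,m(O).$$
Take the infimum over $O$, and then the supremum over $(x',k')$. ∎

### Step 4. A family with controlled overlap

Say that $(x,t)\in\mathcal P$ is *blocked by* $(x',k)\in\mathcal P$ if
$$k\le t,\qquad x\in V_k(x',r),\qquad e_x(k)\le2,\qquad\pi_x(k,t)\le20.$$
Every pair blocks itself.

Construct $\mathcal F\subset\mathcal P$ as follows. For $t=k_0,k_0+1,\dots$ in turn, keep selecting pairs $(x,t)$ which are not blocked by any pair already selected, until none is left. Each stage is finite, because the points selected in it are $r$-separated for $d_t$. Every pair in $\mathcal P$ is then blocked by a member of $\mathcal F$.

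Put $Q=Q_0(1+\ell_*)$.

**Lemma 4.3.** *Let $(x_1,k_1),\dots,(x_s,k_s)$ be distinct members of $\mathcal F$, listed in order of selection. Suppose that some point $z$ lies in all the sets $Z(x_i,k_i,n_i)$. Then:*

1. *$s\le3\,\#(T(x_s)\cap[0,k_s])$;*
2. *if $n_1=Qk_1$, then $s\le\ell_*+6$.*

*Proof.* Let $i<j$. Then $k_i\le k_j$, and $x_j\in V_{k_i}(x_i,r)$ by the triangle inequality. By (F3), $e_{x_j}(k_i)\le e_z(k_i)+1\le2$. Since $(x_j,k_j)$ is not blocked by $(x_i,k_i)$, we must have $\pi_{x_j}(k_i,k_j)>20$. Applying (F3) twice gives
$$\pi_z(k_i,k_j)>16,\qquad\pi_{x_s}(k_i,k_j)>12.\tag{4.4}$$
In particular, the $k_i$ are distinct.

By (F1) and (4.4), an interval disjoint from $T(x_s)$ contains at most two of the $k_i$. Since $k_s\in T(x_s)$, this proves (1).

For (2), the interval $I=[k_1+\ell_*,k_1+Qk_1]$ is a union of three $23$-flat intervals for $z$. If $I\subset[0,k_s]$, these intervals are $27$-flat for $x_s$ by (F3). This contradicts (F2), because $k_1+Qk_1\ge Q_0(k_1+\ell_*)$. So all the $k_i$ lie in $[k_1,k_1+Qk_1]$.

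By (4.4) and superadditivity, a $23$-flat interval for $z$ contains at most two of the $k_i$. Hence at most six of them lie in $I$, and at most $\ell_*$ lie before $I$. ∎

### Step 5. The renewal inequalities

Define
$$w_k=\sum_{x:\,(x,k)\in\mathcal F}\frac1{J_k(x)},\qquad\Omega(N)=\sum_{k\le N}w_k,\qquad\Pi(N)=\sum_{n=0}^Ng(n).$$

Let $x\in A$ and $n\ge n_0:=Q_0k_0$. By (F1) and (F2), the set $T(x)\cap[k_0,n]$ is nonempty. Let $t$ be its last element, and let $(x',k)\in\mathcal F$ block $(x,t)$. The interval $[k,t]$ is $20$-flat for $x$, and $(t,n]$ is a union of two $0$-flat intervals. So $x\in Y(x',k,n-k)$. This proves
$$m(A)\le\sum_{k\le n}w_k\,g(n-k).$$
In particular $g(0)>0$. Summing over $n_0\le n\le N$ gives
$$(N-n_0)\,m(A)\le\Omega(N)\,\Pi(N).\tag{4.5}$$

Next, sum the bound of Lemma 4.2 over the members of $\mathcal F$ with $k\le N$, taking $n=0$. By Lemma 4.3(1) and (A2), each point of $D$ lies in at most $o(N)$ of the sets involved, uniformly in the point. Hence
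$$\Omega(N)=o(N).\tag{4.6}$$
Summing instead over all of $\mathcal F$ with $n=Qk$, and using Lemma 4.3(2), we get
$$\sum_kw_k\,g(Qk)<\infty.\tag{4.7}$$

For fixed $x\in A$, each member of $\mathcal F$ blocks only finitely many pairs $(x,t)$, by (F2). So $x$ lies in $V_k(x',r)$ for infinitely many $(x',k)\in\mathcal F$. The Borel–Cantelli lemma and Lemma 2.4 give $\sum_kw_k=\infty$. By (4.7), it follows that $g(n)\to0$.

Put $\delta_j=g(j)-g(j+1)\ge0$. The sum in (4.7) equals $\sum_j\delta_j\,\Omega(\lfloor j/Q\rfloor)$. By (4.5), $\Omega(\lfloor j/Q\rfloor)\ge\text{const}\cdot(j+1)/\Pi(j)$ for large $j$. Therefore
$$\sum_j\delta_j\frac{j+1}{\Pi(j)}<\infty.\tag{4.8}$$
On the other hand, for every $N$,
$$1=\sum_j\delta_j\frac{\min(j,N)+1}{\Pi(N)}.\tag{4.9}$$

The function $\Pi(N)$ is nondecreasing, and $\Pi(N)/(N+1)$ is nonincreasing. So each term of (4.9) is at most the corresponding term of (4.8). By (4.5) and (4.6), $\Pi(N)\to\infty$, so each term of (4.9) tends to $0$ as $N\to\infty$. Dominated convergence now gives $1=0$. This contradiction proves Proposition 4.1. ∎

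## 5. Proofs of the main results

### Proof of Theorem B

Clearly (a) implies (b) and (c).

The implication (b)$\Rightarrow$(a) follows from Proposition 3.4(2). Here we use that $\mathcal M(x)\subset\mathcal O(\Lambda)$ for almost every $x$, and that there are only countably many hyperbolic SRB measures.

Assume (c). By Lemma 2.1(2), applied to $\mathcal K=\mathcal M(x)$, condition (4.1) holds for one of countably many adapted pairs. After discarding a null set and replacing $x$ by an iterate, we may assume that $x\in X^*$ for this pair. By Proposition 4.1, we may also assume that $T(x)$ has positive upper density.

For $n\in T(x)$, the point $f^nx$ lies in the closed set $\Sigma=\{y:S_jv(y)\le0\text{ for all }j\}$. So some marked limit of the constant sequence $x_i=x$ has $\eta(\Sigma)>0$. At regular points of $\Sigma\cap\Lambda$ we have $\lambda_F^+\le-3c$. Proposition 3.3(3) now gives (a). ∎

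### Finiteness

**Lemma 5.1.** *Let $E\oplus F$ be as in Theorem B. Let $\mathcal K$ be a compact set of invariant measures on $\Lambda$, all satisfying $\lambda_E^-(\mu)>0>\lambda_F^+(\mu)$. Then $\mathcal K$ contains only finitely many hyperbolic SRB measures.*

*Proof.* Take the adapted pair given by Lemma 2.1(2), and put
$$\Gamma=\{z\in\Lambda:S_nu(f^{-n}z)\ge0\ge S_nv(z)\text{ for all }n\ge0\}.$$
By (G1), as in Lemma 2.2, the points of $\Gamma$ have local stable and unstable manifolds of uniform size. These are $\beta$-Lipschitz graphs over $F$ and $E$.

Let $\nu\in\mathcal K$ be a hyperbolic SRB measure. For $\nu$-a.e. $z$, the sums $S_nu(f^{-n}z)$ tend to $+\infty$. If their minimum is attained at $n$, then $y=f^{-n}z$ satisfies $S_ju(f^{-j}y)\ge0$ for all $j$. Also $P(y)\ne\emptyset$, so Lemma 2.3 gives some $t\in T(y)$. Then $f^ty\in\Gamma$. Hence $\nu(\Gamma)>0$, and we can choose $z_\nu\in\Gamma$ with both properties in (P2).

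Suppose that $z_\nu$ and $z_{\nu'}$ are closer than a small constant, depending only on the adapted pair. Near $z_\nu$, the set $\Gamma\cap\Gamma'\cap B(\nu)$ has positive volume in $W^u(z_\nu)$. The stable manifolds of its points cross $W^u(z_{\nu'})$ transversally. By absolute continuity, $B(\nu)$ has positive volume in $W^u(z_{\nu'})$. So $B(\nu)$ meets $B(\nu')$, and $\nu=\nu'$.

The points $z_\nu$ are therefore uniformly separated, so there are finitely many. ∎

### Proof of Theorem A

Put $F_j=E_{j+1}\oplus\dots\oplus E_k$. By domination, $\lambda^-_{G_j}=\lambda^-_{E_j}$ and $\lambda^+_{F_j}=\lambda^+_{E_{j+1}}$. We first treat the extreme indices, using (P3).

*Sources.* A periodic source has a neighbourhood which every other forward orbit visits only finitely often. So no $\mu\in\mathcal O(\Lambda)$ charges the set where all exponents are positive.

*Sinks.* Suppose that $\mu\in\mathcal O(\Lambda)$ charges the set where all exponents are negative. Then it charges the open basin of a periodic sink, and so do all measures near $\mu$. Every $x$ with a limit measure near $\mu$ therefore lies in that basin. Thus $\mu$ is the measure on the sink, and it is isolated in $\mathcal O(\Lambda)$.

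**(i)$\Rightarrow$(ii).** Under (i), $\mathcal O(\Lambda)$ consists of the finitely many hyperbolic SRB measures. Every $E_i$ is definite for each of them, by the condition on the indices.

**(ii)$\Rightarrow$(iii).** Let $\mu\in\mathcal O(\Lambda)$. Let $j\ge0$ be the largest index such that all exponents along $G_j$ are positive $\mu$-almost everywhere. By the case of sources, $j<k$. The measure $\mu$ is a Gibbs $G_j$-state, by Proposition 3.4(1) if $j\ge1$ and by convention if $j=0$.

By (ii) and the maximality of $j$, we have $\mu\{\lambda^+_{F_j}<0\}>0$. Proposition 3.4(2), or the case of sinks if $j=0$, shows that $\mu$ is a hyperbolic SRB measure of index $\dim G_j$. Such a measure satisfies (iii).

**(iii)$\Rightarrow$(i).** For $0\le j<k$, put
$$\mathcal O_j=\{\mu\in\mathcal O(\Lambda):\lambda^-_{G_j}(\mu)>0>\lambda^+_{F_j}(\mu)\},$$
omitting the first inequality when $j=0$. By (iii), domination and the case of sources, these sets partition $\mathcal O(\Lambda)$.

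Each $\mathcal O_j$ is relatively open, because $\lambda^-_{G_j}(\mu)$ is lower semicontinuous in $\mu$ and $\lambda^+_{F_j}(\mu)$ is upper semicontinuous. Hence each $\mathcal O_j$ is also compact.

For almost every $x\in W(\Lambda)$, the connected set $\mathcal M(x)$ lies in a single $\mathcal O_j$. By Theorem B, or the case of sinks if $j=0$, almost every such $x$ lies in the basin of a hyperbolic SRB measure on $\Lambda$.

By (P2), every hyperbolic SRB measure on $\Lambda$ belongs to $\mathcal O(\Lambda)$. So it lies in some $\mathcal O_j$ and has index $\dim G_j$. The set $\mathcal O_0$ is compact and discrete, hence finite. For $j\ge1$, Lemma 5.1 applies to $\mathcal O_j$. This proves (i).

The final assertion of the theorem follows from (ii)$\Rightarrow$(i), since ergodic components of Gibbs $G_j$-states are Gibbs $G_j$-states. ∎

### Proof of Corollary C

For every invariant measure $\mu$ on $\Lambda$, we have $\lambda_E^-(\mu)\ge\int\phi\,d\mu$ and $\lambda_F^+(\mu)\le\int\psi\,d\mu$. So (1.2) implies condition (c) of Theorem B. For finiteness, apply Lemma 5.1 to the compact set of invariant measures on $\Lambda$ with $\int\phi\,d\mu\ge\chi$ and $\int\psi\,d\mu\le-\chi$. ∎

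### Proof of Corollary D

The quantities $\frac1n\log\|Df^n|E^c_i(x)\|$ are Birkhoff averages of continuous functions, so their successive differences tend to zero. By hypothesis, each sequence is therefore eventually of one sign and bounded away from zero.

By domination, there is $j\in\{0,\dots,k\}$ such that the sign is positive exactly for $i\le j$. Put $E=E^u\oplus E^c_1\oplus\dots\oplus E^c_j$, and let $F$ be the sum of the remaining bundles. Then $x$ satisfies condition (c) of Theorem B for $E\oplus F$. ∎

## References

[ABV] J. F. Alves, C. Bonatti, M. Viana, *SRB measures for partially hyperbolic systems whose central direction is mostly expanding*, Invent. Math. 140 (2000).

[ADLP] J. F. Alves, C. L. Dias, S. Luzzatto, V. Pinheiro, *SRB measures for partially hyperbolic systems whose central direction is weakly expanding*, J. Eur. Math. Soc. 19 (2017).

[AP] V. Araújo, V. Pinheiro, *Multidimensional non-uniform hyperbolicity, robust exponential mixing and the basin problem*, arXiv:2504.10264.

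[BCS] J. Buzzi, S. Crovisier, O. Sarig, *Another proof of Burguet's existence theorem for SRB measures of $C^\infty$ surface diffeomorphisms*, arXiv:2201.03165.

[BLT] X. Bai, W. Lin, X. Tian, *Pesin's entropy formula on attractors with continuous invariant splittings*, arXiv:2610.32820.

[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

[Br] A. Brown, *Smoothness of stable holonomies inside center-stable manifolds*, Ergodic Theory Dynam. Systems 42 (2022).

[Bu] D. Burguet, *SRB measures for partially hyperbolic systems with one-dimensional center subbundles*, arXiv:2403.11654.

[BY] D. Burguet, D. Yang, *SRB measures for mostly expanding partially hyperbolic diffeomorphisms via the variational approach*, arXiv:2311.14433.

[CDP] V. Climenhaga, D. Dolgopyat, Ya. Pesin, *Non-stationary non-uniform hyperbolicity: SRB measures for dissipative maps*, Comm. Math. Phys. 346 (2016).

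[CE] E. Catsigeras, H. Enrich, *SRB-like measures for $C^0$ dynamics*, Bull. Pol. Acad. Sci. Math. 59 (2011).

[CM] Y. Cao, Z. Mi, *Physical measures for partially hyperbolic systems with $u$-definite subbundles*, arXiv:2610.24743.

[Er] K. B. Erickson, *The strong law of large numbers when the mean is undefined*, Trans. Amer. Math. Soc. 185 (1973).

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[K] H. Kesten, *The limit points of a normalized random walk*, Ann. Math. Statist. 41 (1970).

[L] S. T. Liao, *On the stability conjecture*, Chinese Ann. Math. 1 (1980).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I, II*, Ann. of Math. 122 (1985).

[MC] Z. Mi, Y. Cao, *Physical measures for partially hyperbolic diffeomorphisms with mixed hyperbolicity*, arXiv:2308.08139.

[R] D. Ruelle, *Ergodic theory of differentiable dynamical systems*, Publ. Math. IHÉS 50 (1979).

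[Va] C. H. Vásquez, *Statistical stability for diffeomorphisms with dominated splitting*, Ergodic Theory Dynam. Systems 27 (2007).

[Vi] M. Viana, *Dynamics: a probabilistic and geometric perspective*, Proceedings of the ICM, Berlin, 1998, Vol. I.
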